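% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1 \NoRunningHeads
\topmatter

\title
Mixing actions of $0$-entropy with simple Lebesgue spectrum for countable amenable groups
\endtitle

\abstract
Every countably infinite amenable group is shown to have a free probability preserving action which is mixing of all orders, has entropy $0$ and has simple Lebesgue spectrum.
More generally, every orthogonal representation quasi-equivalent to the regular one is the Koopman representation of a free $0$-entropy action which is mixing of all orders.
\endabstract

\endtopmatter

\NoBlackBoxes

\document

\head 0. Introduction
\endhead

Throughout the paper, $G$ is a countably infinite discrete amenable group.
Let $T=(T_g)_{g\in G}$ be a measure preserving $G$-action on a standard probability space $(X,\mu)$.
Its {\it Koopman representation\/} $U_T(g)f:=f\circ T_g^{-1}$ will be considered on the space $L^2_0(X,\mu)$ of real square integrable functions with mean zero.
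The action has {\it simple Lebesgue spectrum\/} if $U_T$ is equivalent to the left regular representation $\lambda$ on $\ell^2_{\Bbb R}(G)$.
In other words, the translates $f\circ T_g$, $g\in G$, of a single function form an orthonormal basis of $L^2_0(X,\mu)$.
The action is {\it mixing of all orders\/} if for all bounded measurable $\phi_1,\dots,\phi_l$,
$$
\int\prod_{j=1}^l\phi_j\circ T_{g_j}\,d\mu\to\prod_{j=1}^l\int\phi_j\,d\mu\quad\text{as }g_ig_j^{-1}\to\infty\text{ for all }i\ne j.
$$

Answering a question of Rudolph, Danilenko \cite{Da1} used Poisson suspensions to construct a free mixing $G$-action of entropy $0$.
Simple Lebesgue spectrum is a single property which implies freeness, mixing and entropy $0$, so one may ask whether every $G$ has an action with this property.
For $G=\Bbb Z$ this is the classical problem of Banach and Rokhlin (see \cite{KaLe, \S4.3}).
Lebesgue {\it components\/} of finite multiplicity were found in \cite{MaNa} for $\Bbb Z$ and in \cite{Gu} for certain Abelian torsion groups.
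Some special groups have algebraic examples, such as the multiplicative group of a countably infinite field acting on the dual of the additive group.
The case $G=\Bbb Z$ was settled in 2026 by OpenAI \cite{Op1} with a smooth diffeomorphism of the $3$-torus, which is mixing of all orders by \cite{Op2}.
That construction depends on twist maps and stationary phase.
The aim of this paper is to settle the measure theoretic problem for all amenable groups.

\proclaim{Theorem 0.1} $G$ has a free probability preserving action which is mixing of all orders, has entropy $0$ and has simple Lebesgue spectrum.
\endproclaim

All other multiplicities occur as well.
We say that an orthogonal representation of $G$ on a separable real Hilbert space is of {\it Lebesgue type\/} if its complexification is quasi-equivalent to that of $\lambda$, i.e. their countably infinite multiples are unitarily equivalent.

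\proclaim{Theorem 0.2} Every orthogonal representation $\rho$ of Lebesgue type is equivalent to the Koopman representation of a free probability preserving $G$-action which is mixing of all orders and has entropy $0$.
\endproclaim

For Abelian $G$, take for $\rho$ the direct sum of the subrepresentations of $\lambda$ that correspond to symmetric sets $\{m\ge i\}\subset\widehat G$, $i=1,2,\dots$. This gives the following.

\proclaim{Corollary 0.3} Let $G$ be Abelian and let $m:\widehat G\to\{1,2,\dots,\infty\}$ be measurable with $m(\chi^{-1})=m(\chi)$.
Then $m$ is the spectral multiplicity function of a free mixing $0$-entropy action whose maximal spectral type is Haar measure.
In particular, every nonempty subset of $\{1,2,\dots,\infty\}$ is the set of spectral multiplicities of a mixing $G$-action.
\endproclaim

The symmetry of $m$ is necessary.
The last assertion answers the spectral multiplicity problem surveyed in \cite{Da2}.

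We prove that a generic stationary process with the prescribed covariance spans its whole space $L^2_0$ linearly.
If an observable is orthogonal to the linear span, we perturb the process so that a fixed portion of the observable acquires a very concentrated spectrum, while the covariance of the process is almost unchanged.
That portion is then added to the process as a faint signal, and a linear filter recovers it.
The tools for the perturbation are prepared in \S1 and \S2, the main one being Proposition~2.1.

The general plan of improving the linear prediction of observables and then restoring the exact covariance by a small correction is also that of \cite{Op1}, although no result of that paper is used here.
Our topology is a multiple mixing version of the leash topology \cite{Ti}.
Lemma~1.2 is a noncommutative form of the singularity of Riesz products (cf. \cite{Bo}), and the recursion in \S2 resembles polarization \cite{Ar}.
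F{\o}lner sets are essential for the argument, and we do not decide whether every nonamenable countable group has an action with simple Lebesgue spectrum.

\head 1. Stationary processes and thin operators
\endhead

Let $M$ be the von Neumann algebra of $G$.
Its elements are formal sums $a=\sum_g a(g)g$ that act boundedly on the complex space $\ell^2(G)$ by left convolution.
We write $\|a\|$ for the operator norm, $\tau(a):=a(1)$ for the trace, $a^\natural$ for the center valued trace, and $\|a\|_2:=\tau(a^*a)^{1/2}$.
Conjugation of the coefficients is an antilinear $*$-automorphism $a\mapsto\bar a$ of $M$, and $a$ is called {\it real\/} if $a=\bar a$.
Inverses, positive square roots and central supports of real elements are real.

A {\it process\/} is a family $\xi=(\xi_g)_{g\in G}$ of real centered square integrable random variables.
Processes considered together are always jointly stationary, i.e. their joint law is invariant under the substitutions $g\mapsto gh$, $h\in G$.
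We put
$$
\langle\xi,\eta\rangle:=\Bbb E(\xi_1\eta_1),\quad \|\xi\|^2:=\langle\xi,\xi\rangle,\quad S(\xi,\eta):=\sum_g\Bbb E(\xi_g\eta_1)g,\quad S(\xi):=S(\xi,\xi),
$$
and call $\xi$ and $\eta$ {\it uncorrelated\/} if $S(\xi,\eta)=0$.
The covariance matrix $(\Bbb E(\xi_g\xi_h))_{g,h}$ is the matrix of left convolution by $S(\xi)$.
If it is bounded on $\ell^2(G)$, then $S(\xi)$ is a positive real element of $M$.
In that case, for each real $a\in M$, the series $(a\xi)_g:=\sum_ha(gh^{-1})\xi_h$ converges in $L^2$ and defines a process.
For processes with bounded covariance,
$$
a(b\xi)=(ab)\xi,\qquad S(a\xi,b\eta)=aS(\xi,\eta)b^*,\qquad \|a\xi\|\le\|a\|\,\|\xi\|.\tag1-1
$$
In the same way, real matrices over $M$ act on finite tuples of such processes.

For positive $S\in M$, let
$$
\beta(S):=\tau\big(S(1+S)^{-1}\big)=1-\tau\big((1+S)^{-1}\big).
$$
Since inversion reverses the operator order, $\beta$ is monotone.
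Moreover,
$$
\beta(S+S')\le\beta(S)+\beta(S'),\qquad \beta(aSa^*)\le\max(1,\|a\|^2)\beta(S).\tag1-2
$$
The first inequality follows from $\tau(S(1+S+S')^{-1})\le\beta(S)$ and the same bound for $S'$.
The second follows from $\beta(aSa^*)=\beta(S^{1/2}a^*aS^{1/2})\le\beta(\|a\|^2S)$.

Let $z_{II}$ be the central projection such that $Mz_{II}$ is of type II and $M(1-z_{II})$ is of type I.
We call a positive $S\in M$ {\it $(\kappa,\epsilon)$-thin\/} if
$$
\beta(S)\le\epsilon\quad\text{and}\quad\tau(zS)\le\kappa\tau(z)+\epsilon\ \text{ for each central projection }z\le z_{II}.
$$
The second condition and Lemmas 1.1 and 1.3 are needed only for Theorem~0.2.
The next lemma is a special case of Popa's intertwining criterion \cite{Po, \S2}; we include the short argument.

\proclaim{Lemma 1.1} There is a sequence $g_m\to\infty$ in $G$ such that $\|z_{II}(g_mx)^\natural\|_2\to0$ for each $x\in M$.
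\endproclaim

\demo{Proof}
We may assume that $N:=Mz_{II}\ne0$.
We claim that for $x_1,\dots,x_r\in N$ and $\delta>0$ there is $g\in G$ with $\sum_i\|(gx_i)^\natural\|_2^2<\delta$.
Let $Z$ be the center of $N$.
Consider the Hilbert $N$-bimodule $L^2(N)\otimes_ZL^2(N)$, in which
$$
\langle x\otimes y,x'\otimes y'\rangle=\tau\big(((x')^*x)^\natural(y(y')^*)^\natural\big).
$$
If the claim fails, each vector $\sum_igx_i\otimes x_i^*g^{-1}$, $g\in G$, has inner product at least $\delta$ with $z_{II}\otimes z_{II}$.
So the vector $\omega$ of minimal norm in their closed convex hull is nonzero.
It commutes with $G$ and hence with $N$.
Since $N$ is of type II, its unit is a sum of $m$ equivalent orthogonal projections $e_1,\dots,e_m$ for every $m$.
The orthogonal projection $P_m:\omega'\mapsto\sum_le_l\omega'e_l$ fixes $\omega$.
However $\|P_m(x\otimes y)\|^2\le\|x\|^2\|y\|^2/m$, so $P_m\to0$ strongly.
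This contradiction proves the claim.

Applying the claim to the finite subsets of a countable $\|\cdot\|_2$-dense subset of $N$, we obtain $(g_m)$.
It tends to infinity because $z_{II}(gg^{-1})^\natural=z_{II}\ne0$ for each $g$.
\qed
\enddemo

\proclaim{Lemma 1.2} Let $B,D\subset G$ be finite nonempty sets and let $\epsilon>0$.
There are a finite nonempty set $C\subset G$ and signs $s:C\to\{\pm1\}$ such that
\roster
\item"(i)" $Bc(c')^{-1}B^{-1}\cap D=\emptyset$ for all $c\ne c'$ in $C$, and
\item"(ii)" $aa^*$ is $(2,\epsilon)$-thin, where $a:=(\#C)^{-1/2}\sum_{c\in C}s(c)c$.
\endroster
\endproclaim

\demo{Proof}
We may assume that $1\in D$.
Starting with $C_0:=\{1\}$ and $a_0:=1$, we put
$$
C_{n+1}:=C_n\cup C_nq,\qquad a_{n+1}:=a_n(1+\zeta q)/\sqrt2,
$$
where $q\in G$ and $\zeta\in\{\pm1,\pm i\}$ are chosen below.
If $q$ avoids a certain finite set, then (i) passes from $C_n$ to $C_{n+1}$ and $C_n\cap C_nq=\emptyset$.
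Thus $2^{n/2}a_n$ has support $C_n$, its coefficients there are fourth roots of unity, and $\|a_n\|_2=1$.

Let $S:=a_na_n^*$, $R:=(1+S)^{-1}$ and $Q:=a_n^*R^2a_n$.
Then $0\le Q\le a_n^*Ra_n\le1$.
As $\tau(S)=1$, the Cauchy--Schwarz inequality gives $\tau(Q)=\tau(SR^2)\ge\beta(S)^2>0$.
Given $L$, we pick terms $t_1,\dots,t_L$ of the sequence from Lemma~1.1, one after another, so that each $q=t_jt_i^{-1}$ with $i<j$ avoids the finite set above and satisfies
$$
\|z_{II}(qa_n^*a_n)^\natural\|_2\le2^{-n-2}\epsilon.\tag1-3
$$
For $Q_i:=t_i^{-1}Qt_i$ we have $\sum_{i,j}\tau(Q_iQ_j)=\|\sum_iQ_i\|_2^2\ge L^2\tau(Q)^2$, and the diagonal terms contribute at most $L$.
Hence, for large $L$, one of these elements $q$ satisfies
$$
\tau(qQq^{-1}Q)=\tau(Q_iQ_j)\ge\tau(Q)^2/2\ge\beta(S)^4/2.
$$
We fix this $q$.
Let $h:=(\zeta q+\bar\zeta q^{-1})/2$, so that $a_{n+1}a_{n+1}^*=S_\zeta:=S+a_nha_n^*$.
The self-adjoint operator $Y:=R^{1/2}a_nha_n^*R^{1/2}$ has norm less than $1$, and $1+S_{\pm\zeta}=R^{-1/2}(1\pm Y)R^{-1/2}$.
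The mean of $(1+Y)^{-1}$ and $(1-Y)^{-1}$ is at least $1+Y^2$. Therefore
$$
\beta(S)-\frac{\beta(S_\zeta)+\beta(S_{-\zeta})}2\ge\tau(RY^2)=\tau(h\,a_n^*Ra_n\,hQ)\ge\tau(hQhQ).
$$
The mean of $\tau(hQhQ)$ over $\zeta\in\{1,i\}$ equals $\tau(qQq^{-1}Q)/2$.
So we can choose $\zeta$ with $\beta(S_\zeta)\le\beta(S)-\beta(S)^4/4$.

It follows that $\beta(a_na_n^*)\to0$.
By \thetag{1-3}, for each central projection $z\le z_{II}$, the number $\tau(za_na_n^*)$ changes by at most $2^{-n-2}\epsilon$ when $n$ is replaced by $n+1$.
Thus $a_na_n^*$ is $(1,\epsilon/2)$-thin for large $n$, and so is $\bar a_n\bar a_n^*$.
Fix such an $n$ and put $C:=C_n$ and $a:=((1+i)a_n+(1-i)\bar a_n)/2$.
The coefficients of $a$ on $C$ are $\pm2^{-n/2}$, and $aa^*\le a_na_n^*+\bar a_n\bar a_n^*$.
Now (ii) follows from \thetag{1-2}.
\qed
\enddemo

\proclaim{Lemma 1.3} Let $p\in M$ be a real projection with central support $1$.
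There is an integer $k\ge1$ such that for all $\kappa,\delta>0$ and all sufficiently small $\epsilon>0$ the following holds.
For each real $(\kappa,\epsilon)$-thin $S$ there are real contractions $u_1,\dots,u_k\in pM$ with
$$
e:=\sum_{l=1}^ku_l^*u_l\le1\quad\text{and}\quad\tau((1-e)S)\le\delta.
$$
\endproclaim

\demo{Proof}
If $p=1$, take $k=1$ and $u_1=1$.
In general we use the known fact that the type I summand of the von Neumann algebra of a discrete group has bounded degree: it is either zero or the von Neumann algebra of a virtually Abelian quotient group (\cite{Fo}, \cite{Ta}).
Hence $1-z_{II}$ is a sum of finitely many, say $k_0$, orthogonal abelian projections.
Each of them is subequivalent to $p$.

Let $e_0$ be the spectral projection of $S$ for $(1,\infty)$.
Since $\beta(S)\le\epsilon$, we have $\tau(e_0)\le2\epsilon$ and $\tau((1-e_0)S)\le2\epsilon$.
Write $z_{II}=z+z'$ with central projections $z,z'$ such that $ze_0^\natural\le zp^\natural$ and $z'e_0^\natural\ge z'p^\natural$.
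Then $ze_0$ is subequivalent to $p$, and $\tau(z'p^\natural)\le2\epsilon$.
As $p^\natural$ has full support, $\tau(z')\to0$ when $\epsilon\to0$, uniformly in $S$.
So for small $\epsilon$ the projection $f:=1-z_{II}+ze_0$ satisfies
$$
\tau((1-f)S)=\tau(z'S)+\tau(z(1-e_0)S)\le\kappa\tau(z')+3\epsilon\le\delta.
$$
We have $f=\sum_{l=0}^{k_0}v_l^*v_l$ for some partial isometries $v_l\in pM$.
Let $u_1,\dots,u_k$, where $k:=2k_0+2$, be the real elements $(v_l+\bar v_l)/2$ and $(v_l-\bar v_l)/2i$.
Then $e=(f+\bar f)/2$, and $\tau(eS)=\tau(fS)$ because $S$ is real.
\qed
\enddemo

\head 2. Separated functions
\endhead

A {\it dyadic group\/} is a finite or countable product of groups of order $2$, equipped with its Haar probability measure.
Its characters take the values $\pm1$.
Let $\Cal E=\Cal E_1\oplus\Cal E_2$ be a finite dimensional Euclidean space and let $A$ be a dyadic group.
We call $H\in L^2(A,\Cal E)$ {\it separated\/} if it has mean zero and each Fourier coefficient $\widehat H(\chi)$ lies in $\Cal E_1\cup\Cal E_2$.
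Thus the two components of $H$ have disjoint Fourier supports.
In particular, they are uncorrelated.
Up to approximation, there is no other restriction on the law of $H$.

\proclaim{Proposition 2.1} Let $W=(U,V)$ be a centered square integrable random vector in $\Cal E_1\oplus\Cal E_2$ with $\Bbb E(U\otimes V)=0$, and let $\delta>0$.
There are a separated function $H$ on a finite dyadic group $A$ and a coupling of $W$ with a uniformly distributed $x\in A$ such that $\Bbb E|W-H(x)|^2<\delta$.
\endproclaim

For a square integrable random vector $W$ in $\Cal E$, let $\Delta(W)$ be the infimum of $\Bbb E|W-H(x)|^2$ over all separated functions $H$ on dyadic groups and all couplings of $W$ with a Haar distributed $x$.
Finite groups suffice here, because conditional expectations onto finitely many coordinates preserve separatedness.
Clearly $\Delta(tW)=t^2\Delta(W)$ for $t>0$.
Also $\Delta^{1/2}$ is the distance to a set of laws in the quadratic Wasserstein metric, so it is $1$-Lipschitz for that metric.

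\proclaim{Lemma 2.2} Let $H$ and $K$ be separated functions on finite dyadic groups $Y$ and $Y'$.
Let $(y,y')$ be any coupling of the uniform distributions on $Y$ and $Y'$, and let $\varepsilon$ be an independent uniform sign.
Then $\Delta(H(y)+\varepsilon K(y'))=0$.
\endproclaim

\demo{Proof}
Let $\nu$ be the law of $H(y)+\varepsilon K(y')$, and let $\pi(\cdot\mid s)$ be the conditional law of $y$ given $y'=s$.
We construct dyadic groups $Z_n$, separated functions $\Phi_n$ on $Z_n$, maps $y_n:Z_n\to Y$ and sets $R_n\subset Z_n$ of measure $r_n\to0$ such that
\roster
\item"(a)" $\Phi_n=H\circ y_n$ on $R_n$, and $y_n$ is uniformly distributed conditionally on $R_n$;
\item"(b)" $\Phi_n$ has law $\nu$ conditionally on $Z_n\setminus R_n$.
\endroster
Conditions on null sets are regarded as vacuous.
The law of $\Phi_n$ is then the mixture of $\nu$ and the law of $H(y)$ with weights $1-r_n$ and $r_n$, which proves the lemma.

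Let $Z_0=R_0:=Y$, $y_0:=\text{id}$ and $\Phi_0:=H$.
Fix an infinite dyadic group $\Omega$ and a uniformly distributed function $\vartheta:\Omega\to[0,1]$.
Given the $n$-th stage, let
$$
Z_{n+1}:=Y'\times Z_n^{Y'}\times\Omega\times\{\pm1\},
$$
and write its points as $(t,u,\omega,\varepsilon)$ with $u=(u_s)_{s\in Y'}$.
Let $J$ be the event that
$$
u_s\in R_n\text{ for all }s\in Y'\quad\text{and}\quad\vartheta(\omega)\le\prod_{s\in Y'}\pi(y_n(u_s)\mid s).
$$
It depends only on $(u,\omega)$.
We put
$$
\Phi_{n+1}:=\Phi_n(u_t)+\varepsilon1_JK(t),\quad y_{n+1}:=y_n(u_t),\quad R_{n+1}:=\{u_t\in R_n\}\setminus J.
$$
By (a), $J$ has measure $(r_n/\#Y)^{\#Y'}$, and conditionally on $J$ the variable $y_n(u_s)$ has law $\pi(\cdot\mid s)$ for each $s$.
Hence, conditionally on $J$, the triple $(y_{n+1},t,\varepsilon)$ has the law of $(y,y',\varepsilon)$.
So $\Phi_{n+1}$ has law $\nu$ on $J$.
It also has law $\nu$ on $\{u_t\notin R_n\}$, and (b) follows.
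The variable $y_{n+1}$ is uniform both on $\{u_t\in R_n\}$ and on its subset $J$, and (a) follows.
Finally $r_{n+1}=r_n-(r_n/\#Y)^{\#Y'}$, which forces $r_n\to0$.

It remains to see that $\Phi_{n+1}$ is separated.
With $\psi$ and $\chi$ running over the characters of $Y'$ and $Z_n$ respectively,
$$
\Phi_n(u_t)=\frac1{\#Y'}\sum_{s\in Y'}\sum_\psi\sum_{\chi\ne1}\psi(s)\widehat\Phi_n(\chi)\,\psi(t)\chi(u_s).
$$
As $\chi\ne1$, the characters $\psi(t)\chi(u_s)$ are nontrivial and pairwise distinct.
None of them involves $\varepsilon$.
On the other hand, every character occurring in $\varepsilon1_J(u,\omega)K(t)$ involves $\varepsilon$, and its coefficient is a scalar multiple of a Fourier coefficient of $K$.
\qed
\enddemo

\demo{Proof of Proposition 2.1}
First let $W$ be any square integrable random vector in $\Cal E$.
Let $W'$ be an independent copy of it and put $W_\pm:=(W\pm W')/2$.
Take separated functions $H,K$ on finite groups and couplings of $W_+$ with $y$ and of $W_-$ with $y'$, where $y$ and $y'$ are uniform on these groups.
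Realize both couplings on an extension of the space of $(W,W')$, and add an independent uniform sign $\varepsilon$.
Then $W_++\varepsilon W_-$ has the law of $W$, and
$$
\Bbb E|W_++\varepsilon W_--H(y)-\varepsilon K(y')|^2=\Bbb E|W_+-H(y)|^2+\Bbb E|W_--K(y')|^2.
$$
By Lemma~2.2 and the Lipschitz property, $\Delta(W)\le\Delta(W_+)+\Delta(W_-)$.

We iterate this inequality $n$ times.
Each of the resulting $2^n$ terms has the form $\Delta(2^{-n}\sum_{j=1}^{2^n}\sigma_jW_j)$, where the $W_j$ are independent copies of $W$ and $\sigma_j=\pm1$.
By homogeneity,
$$
\Delta(W)\le\max_\sigma\Delta\bigg(2^{-n/2}\sum_{j=1}^{2^n}\sigma_jW_j\bigg).
$$
Now let $W$ be as in the proposition, and choose maximizing signs for each $n$.
By Lindeberg's theorem the normalized sums converge in law to a centered Gaussian vector $\Gamma$ with the covariance of $W$.
They have the same second moment as $\Gamma$, so they converge in the Wasserstein metric.
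Thus $\Delta(W)\le\Delta(\Gamma)$.
The two components of $\Gamma$ are uncorrelated and hence independent.
Therefore $\Gamma$ has the law of a function $(H_1(\omega_1),H_2(\omega_2))$ on $\Omega\times\Omega$ with centered $H_1$ and $H_2$.
This function is separated, so $\Delta(\Gamma)=0$.
\qed
\enddemo

We next arrange copies of a separated function in $G$ so that their first components are uncorrelated while their second components have thin covariance.

\proclaim{Lemma 2.3} Let $F\subset G$ be finite and nonempty, and let $(\widetilde U,\widetilde V):A\to\Cal E_1\oplus\Bbb R^F$ be a separated function on a finite dyadic group.
There is $\kappa>0$ with the following property.
For each $\epsilon>0$ and each finite $D\subset G$ containing $1$, there are a finite nonempty set $L\subset G$ and jointly defined random variables $x_c$, $c\in L$, each uniform on $A$, such that
\roster
\item"(i)" $Fc(c')^{-1}F^{-1}\cap D=\emptyset$ for $c\ne c'$ in $L$; in particular, the sets $Fc$ are disjoint;
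\item"(ii)" $\widetilde U(x_c)$ is uncorrelated with $\widetilde U(x_{c'})$ for $c'\ne c$, and with $\widetilde V(x_{c'})$ for all $c'$;
\item"(iii)" $\Bbb E(QQ^*)/\#(FL)$ is $(\kappa,\epsilon)$-thin, where $Q:=\sum_{f\in F}\sum_{c\in L}\widetilde V_f(x_c)fc$.
\endroster
\endproclaim

\demo{Proof}
If $\widetilde V=0$, take $L=\{1\}$.
Otherwise let $\chi_1,\dots,\chi_m$ be the Fourier support of $\widetilde V$.
Write $\sum_f\widetilde V_f(x)f=\sum_j\chi_j(x)V_j$ with real $V_j\in M$, and put $t_j:=\max(1,\|V_j\|^2)$ and $\kappa:=2\sum_jt_j$.
For $j=1,\dots,m$ in turn, let $L_j:=C_1\cdots C_{j-1}$, with $L_1=\{1\}$, and apply Lemma~1.2 to $FL_j$, $D$ and $\epsilon_j:=\epsilon/(mt_j\#L_j)$.
This gives $C_j$, $s_j$ and $a_j$.
Let $L:=C_1\cdots C_m$.
By considering the last index at which two tuples differ, we see that each $c\in L$ has a unique expression $c=c_1\cdots c_m$ with $c_j\in C_j$, and that (i) holds.

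Take independent random elements $u$ and $y_j(b)$, $1\le j\le m$, $b\in C_j$, of $A$.
Here $u$ is uniform on $A$ and $y_j(b)$ is uniform on the coset $\{\chi_j=s_j(b)\}$.
Put
$$
x_c:=u+y_1(c_1)+\dots+y_m(c_m).
$$
Averaging over $u$ shows that $\Bbb E(\chi(x_c)\chi'(x_{c'}))=0$ for distinct characters $\chi,\chi'$.
Next, $\Bbb E\chi(y_j(b))=0$ unless $\chi\in\{1,\chi_j\}$.
So if $\chi\ne1$ and $c\ne c'$, then $\Bbb E(\chi(x_c)\chi(x_{c'}))=0$, with one exception.
If $\chi=\chi_j$ and $c,c'$ differ only in the $j$-th factor, this expectation equals $s_j(c_j)s_j(c_j')$.
Since the Fourier support of $\widetilde U$ avoids $1,\chi_1,\dots,\chi_m$, we obtain (ii).
We also obtain
$$
S:=\frac{\Bbb E(QQ^*)}{\#(FL)}=\sum_{j=1}^m\frac1{\#F\,\#L_j}\sum_{b\in L_j}(V_jb)\,a_ja_j^*\,(V_jb)^*.
$$
By \thetag{1-2}, $\beta(S)\le\sum_j\#L_j\,t_j\epsilon_j=\epsilon$.
For a central projection $z\le z_{II}$, we have $\tau(zS)\le\sum_jt_j\tau(za_ja_j^*)\le\kappa\tau(z)+\epsilon$.
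\qed
\enddemo

\head 3. Proof of Theorems 0.1 and 0.2
\endhead

Fix $\rho$ of Lebesgue type. The proof consists of six steps.

{\sl Step 1.}
We introduce a Baire space of processes which generate $\rho$.
Every nonzero subrepresentation of $\rho$ has a nonzero bounded intertwiner into $\ell^2(G)$.
Take its real or imaginary part and then the polar decomposition.
This produces a nonzero subrepresentation equivalent to $\ell^2_{\Bbb R}(G)p$ for a real projection $p\in M$.
By exhaustion,
$$
\rho\cong\bigoplus_{i=1}^\infty\ell^2_{\Bbb R}(G)p_i\tag3-1
$$
with real projections $p_i$, some of which may vanish.
Their central supports $z_i$ have supremum $1$, since $\rho$ is of Lebesgue type.
Collecting the centrally orthogonal pieces $p_i\prod_{j<i}(1-z_j)$ into one summand, we may assume that $p_1$ has central support $1$.
Let $k$ be given by Lemma~1.3 for $p_1$.
For $\rho=\lambda$ we simply take $p_1=1$ and $p_i=0$ for $i>1$.

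Let $X:=[-\infty,\infty]^{\Bbb N\times G}$, with coordinates $\xi^i_g$.
Let $T$ be the shift action, $\xi^i_g\circ T_h=\xi^i_{gh}$.
Denote by $\Cal D$ the algebra over $\Bbb Q$ generated by $1$ and the functions $\arctan\xi^i_g$.
It is countable, shift invariant and dense in $C(X)$.
Its elements are bounded Lipschitz functions of finitely many coordinates.
Let $\Cal M$ be the set of invariant probability measures on $X$ for which $T$ is mixing of all orders.
We topologize $\Cal M$ by the countably many pseudometrics
$$
\sup_{g_1,\dots,g_l\in G}\bigg|\int\prod_{j=1}^l\phi_j\circ T_{g_j}\,d\mu-\int\prod_{j=1}^l\phi_j\circ T_{g_j}\,d\mu'\bigg|,\qquad \phi_1,\dots,\phi_l\in\Cal D.\tag3-2
$$
A Cauchy sequence has a weak limit, and the integrals in \thetag{3-2} converge uniformly in $(g_1,\dots,g_l)$.
Hence the limit is mixing of all orders, and $\Cal M$ is completely metrizable.

Let $\Cal W$ consist of those $\mu\in\Cal M$ under which the $\xi^i$ are pairwise uncorrelated processes with $S(\xi^i)=p_i$.
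It contains the law of $(p_i\gamma^i)_i$, where the $\gamma^i_g$ are independent standard Gaussian variables, because this law is a factor of a Bernoulli action.
The equalities $\int(\xi^i_1)^2d\mu=\tau(p_i)$, $i\in\Bbb N$, define a $G_\delta$ subset of $\Cal M$, since their left-hand sides are lower semicontinuous.
Along a convergent sequence in this subset, the square of each coordinate is uniformly integrable.
So on this subset the integral of a continuous function of finitely many real coordinates with at most quadratic growth depends continuously on $\mu$.
In particular, $\Cal W$ is relatively closed there.
Thus $\Cal W$ is a nonempty Baire space.

For $\mu\in\Cal W$, let $\Cal H_\mu$ be the closed linear span of $1$ and all $\xi^i_g$ in $L^2(X,\mu)$.
For $\phi\in\Cal D$, let $r_\phi(\mu)$ be the squared distance from $\phi$ to $\Cal H_\mu$.
As an infimum of continuous functions, $r_\phi$ is upper semicontinuous on $\Cal W$.
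In Steps 2--5 we show that for all $\mu\in\Cal W$ and $\phi\in\Cal D$ there are $\mu_n\in\Cal W$ with
$$
\mu_n\to\mu\quad\text{and}\quad\limsup_{n\to\infty}r_\phi(\mu_n)\le\Big(1-\frac1{8k^2}\Big)r_\phi(\mu).\tag3-3
$$

{\sl Step 2.}
We modify the process on random clusters of F{\o}lner sets.
Fix $\mu$ and $\phi$ and put $r:=r_\phi(\mu)$.
Let $v_1$ be the component of $\phi$ orthogonal to $\Cal H_\mu$, and let $v_g:=v_1\circ T_g$.
Then $v$ is a process, it is uncorrelated with every $\xi^i$, and $\|v\|^2=r$.
Fix a left F{\o}lner sequence $(F_n)$.
The objects defined below depend on $n$, but we omit this from the notation. In particular, $F:=F_n$.

Apply Proposition~2.1 to $U:=(\xi^i_f)_{i\le n,f\in F}$ and $V:=(v_f)_{f\in F}$.
We get a separated function $(\widetilde U,\widetilde V)$ on a finite dyadic group and a coupling such that
$$
\Bbb E\big(|U-\widetilde U(x)|^2+|V-\widetilde V(x)|^2\big)\le1/n.\tag3-4
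$$
The covariance matrix of $U$ is a compression of a projection, so it is at most the identity.
By starting from a better approximation and multiplying $\widetilde U$ by a number slightly less than $1$, we arrange the same bound for $\widetilde U(x)$.
Note that $\sigma^2:=\Bbb E|\widetilde V(x)|^2/\#F\to r$ as $n\to\infty$.

Let $\kappa$ be given by Lemma~2.3.
Choose $\epsilon\le n^{-3}$ so small that Lemma~1.3 applies to $p_1$, $\kappa$ and $\delta=1/n$.
Now apply Lemma~2.3 $n$ times, with $\epsilon/n$ in place of $\epsilon$.
For $\alpha=1,\dots,n$, this gives a set $L_\alpha$, an array $(x^\alpha_c)_{c\in L_\alpha}$ and a random element $Q_\alpha$ of $M$.
Enlarging $D$ each time, we make the finite sets
$$
D_\alpha:=\bigcup_{c\ne c'\in L_\alpha}Fc(c')^{-1}F^{-1},\qquad\alpha=1,\dots,n,
$$
pairwise disjoint.

Declare each pair $(\alpha,h)\in\{1,\dots,n\}\times G$ {\it active\/} with probability $\theta_\alpha:=1/(2n\,\#(FL_\alpha))$, and attach to it a copy $(x^{\alpha,h}_c)_c$ of the $\alpha$-th array.
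Take also a {\it background\/} sample of $(\xi,v)$ under $\mu$.
All these choices are independent.
The {\it cluster\/} of $(\alpha,h)$ is the set $FL_\alpha h$.
It is the disjoint union of the {\it tiles\/} $Fch$, $c\in L_\alpha$.
Clusters of different pairs are counted as different.
The expected number of active clusters containing a given point of $G$ is $1/2$.

If $g$ lies in exactly one active cluster, and $g=fch$ in this cluster, we put
$$
\tilde\xi^i_g:=\widetilde U^i_f(x^{\alpha,h}_c)\quad(i\le n),\qquad\tilde v_g:=\widetilde V_f(x^{\alpha,h}_c).
$$
Otherwise we let $\tilde\xi^i_g$ and $\tilde v_g$ be the background values $\xi^i_g$ and $v_g$.
Finally, let $w_g$ be the sum of the values $\widetilde V_f(x^{\alpha,h}_c)$ over {\it all\/} active clusters containing $g$.
The construction commutes with right translations, so $\tilde\xi^1,\dots,\tilde\xi^n,\tilde v,w$ are jointly stationary.

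Condition on the set of active pairs.
All the variables just defined are then centered.
By Lemma~2.3(ii), the covariance matrix of $(\tilde\xi^i_g)_{i,g}$ is block diagonal, with one block for each tile and one for the background.
Each block is at most the identity.
By the same lemma, the $\tilde\xi^i_g$ are uncorrelated with the $w_{g'}$.
Averaging over the set of active pairs, we obtain
$$
0\le\widetilde S:=\big(S(\tilde\xi^i,\tilde\xi^j)\big)_{i,j\le n}\le1\quad\text{and}\quad S(\tilde\xi^i,w)=0.\tag3-5
$$
Different clusters contribute independent centered terms to $w$. Hence
$$
S(w)=\sum_\alpha\theta_\alpha\Bbb E(Q_\alpha Q_\alpha^*)\ \text{ is $(\kappa,\epsilon)$-thin},\qquad\|w\|^2=\sigma^2/2.\tag3-6
$$
If the point $1\in G$ lies in exactly one active cluster, then $\tilde v_1=w_1$.
Otherwise $\tilde v_1$ and $w_1$ are conditionally independent.
Given that a particular cluster containing $1$ is active, it is the only such cluster with probability at least $1/2$.
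Therefore
$$
\langle\tilde v,w\rangle\ge\frac12\sum_\alpha\theta_\alpha\,\#(FL_\alpha)\,\sigma^2=\sigma^2/4.\tag3-7
$$

{\sl Step 3.}
We check that the modification has little effect on the statistics.
Using the coupling from \thetag{3-4} and independent randomizations, attach a sample of $(U,V)$ to each $x_c^{\alpha,h}$.
Define $(\hat\xi,\hat v)$ in the same way as $(\tilde\xi,\tilde v)$, with these samples in place of $(\widetilde U,\widetilde V)$.
Then $\|\hat\xi^i-\tilde\xi^i\|^2\le1/n$ and $\|\hat v-\tilde v\|^2\le1/n$.

Fix a finite set $K\subset G$.
Say that $Kg$ is {\it cut\/} if a tile of an active cluster meets it without containing it.
The number of $t\in G$ such that $Ft$ meets $Kg$ without containing it is at most $\sum_{a,b\in K}\#(a^{-1}F\setminus b^{-1}F)$.
Since $\sum_\alpha\theta_\alpha\#L_\alpha=1/(2\#F)$, we have, uniformly in $g$,
$$
\Bbb P(Kg\text{ is cut})\le\frac1{2\#F}\sum_{a,b\in K}\#(a^{-1}F\setminus b^{-1}F)\to0.\tag3-8
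$$
Two points $a,b$ can lie in different tiles of the cluster of $(\alpha,h)$ only if $ab^{-1}\in D_\alpha$.
This holds for at most one $\alpha$.
Hence, for all $g,g'\in G$,
$$
\Bbb P(Kg\text{ and }Kg'\text{ meet different tiles of one active cluster})\le\frac{(\#K)^2}{2n}.\tag3-9
$$

Condition again on the set of active pairs.
If $K$ is not cut, it receives all its values from one source, which is a single tile or the background.
Then the law of $(\hat\xi,\hat v)$ on $K$ is that of $((\xi^i)_{i\le n},v)$.
In any case, each single variable $\hat\xi^i_g$ or $\hat v_g$ has its original law.
Together with \thetag{3-8}, this shows that for each Lipschitz function $\Psi$ of finitely many of the variables $\xi^i_g,v_g$,
$$
\Bbb E\,\Psi(\tilde\xi,\tilde v)^2\to\Bbb E\,\Psi(\xi,v)^2.\tag3-10
$$

We also claim that for all $\phi_1,\dots,\phi_l\in\Cal D$,
$$
\sup_{g_1,\dots,g_l}\bigg|\Bbb E\prod_j(\phi_j\circ T_{g_j})(\hat\xi)-\int\prod_j\phi_j\circ T_{g_j}\,d\mu\bigg|\to0.\tag3-11
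$$
Suppose that the difference stays away from $0$ along a subsequence of $n$ and some tuples $(g_j)$ depending on $n$.
Passing to a further subsequence, we may assume that each $g_ig_j^{-1}$ is constant or tends to infinity.
Factors with constant $g_ig_j^{-1}$ can be merged, since $\Cal D$ is a shift invariant algebra.
So we may assume that $g_ig_j^{-1}\to\infty$ for all $i\ne j$.
Choose $K$ such that the $\phi_j$ depend only on coordinates over $K$.
By \thetag{3-8} and \thetag{3-9}, with probability tending to $1$, no set $Kg_j$ is cut and no two of them meet different tiles of one active cluster.
For such a set of active pairs, partition the indices $j$ according to the source of $Kg_j$.
The sources that occur are independent.
Hence the conditional expectation of the product equals
$$
\prod_I\int\prod_{j\in I}\phi_j\circ T_{g_j}\,d\mu,
$$
where $I$ runs over the partition.
There are finitely many partitions, and for each of them this expression tends to $\prod_j\int\phi_j\,d\mu$ because $\mu\in\Cal M$.
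Thus both terms in \thetag{3-11} have the same limit, a contradiction.

{\sl Step 4.}
We restore the covariance and insert a part of $w$.
Let $\gamma^i_g$ be independent standard Gaussian variables, independent of everything above.
Let $P:=\text{diag}(p_1,\dots,p_n)$.
By \thetag{3-5}, $P-P\widetilde SP\ge0$. We put
$$
(\eta^i)_{i\le n}:=P\tilde\xi+(P-P\widetilde SP)^{1/2}(\gamma^i)_{i\le n},\qquad\eta^i:=p_i\gamma^i\quad(i>n).
$$
The $\eta^i$ are uncorrelated with one another and with $w$, and $S(\eta^i)=p_i$.
For fixed $i$, the contractions $S(\tilde\xi^i)$ converge to $p_i$ coefficientwise, by \thetag{3-10} and polarization.
So they converge weakly in $\ell^2(G)$, and
$$
\|\eta^i-\tilde\xi^i\|^2=\tau\big((1-p_i)S(\tilde\xi^i)\big)+\tau\big(p_i-p_iS(\tilde\xi^i)\big)\to0.\tag3-12
$$

Apply Lemma~1.3 to $S(w)$, using \thetag{3-6}.
We have $\|w-ew\|^2\le\tau((1-e)S(w))\le1/n$.
Also $\|\tilde v\|^2\to r$ by \thetag{3-10}.
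In view of \thetag{3-7}, there is $u\in\{u_1,\dots,u_k\}$ such that $w':=u^*uw$ satisfies
$$
\langle\tilde v,w'\rangle\ge\frac r{4k}-o(1),\qquad\|w'\|^2\le\|w\|^2=\frac r2+o(1).
$$
Consequently,
$$
\Big\|\tilde v-\frac{w'}{2k}\Big\|^2\le\Big(1-\frac1{8k^2}\Big)r+o(1).\tag3-13
$$

Let $y:=uw$ and $S:=S(y)=uS(w)u^*$.
Then $S\in p_1Mp_1$, and $\beta(S)\le n^{-3}$ by \thetag{1-2}.
Put $R:=(1+n^{-2}S)^{-1/2}$ and
$$
\zeta^1:=R(\eta^1+n^{-1}y),\qquad\zeta^i:=\eta^i\quad(i>1).
$$
The $\zeta^i$ are pairwise uncorrelated, and $S(\zeta^1)=R(p_1+n^{-2}S)R=p_1$.
Since $1-R\le n^{-2}S/2$,
$$
\|\zeta^1-\eta^1\|^2=2\tau(p_1(1-R))\le n^{-2}\|y\|^2\to0.\tag3-14
$$
On the other hand, $S(y,\zeta^1)=n^{-1}SR$, and \thetag{1-1} yields
$$
\|y-n^{-1}SR\zeta^1\|^2=\tau(S-n^{-2}S^2R^2)=\tau(SR^2)=n^2\beta(n^{-2}S)\le1/n.
$$
Applying the contraction $u^*$, we see that
$$
\text{$w'_1$ is within $n^{-1/2}$ of the closed linear span of $\{\zeta^1_g\mid g\in G\}$.}\tag3-15
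$$

{\sl Step 5.}
We complete the category argument.
Let $\mu_n$ be the law of $\zeta=(\zeta^i)_{i\in\Bbb N}$.
It defines a factor of the product of $(X,\mu,T)$ with a Bernoulli action, so it is mixing of all orders.
Thus $\mu_n\in\Cal W$.
By \thetag{3-12} and \thetag{3-14}, both $\|\zeta^i-\tilde\xi^i\|$ and $\|\zeta^i-\hat\xi^i\|$ tend to $0$ for each $i$.
The functions in $\Cal D$ are bounded and Lipschitz, and the processes are jointly stationary.
So \thetag{3-11} remains true with $\zeta$ in place of $\hat\xi$.
This means that $\mu_n\to\mu$.

Given $\delta>0$, choose a finite linear combination $\psi$ of $1$ and the coordinates such that $\|\phi-\psi-v_1\|_{L^2(\mu)}<\delta$.
By \thetag{3-10}, $\|\phi(\zeta)-\psi(\zeta)-\tilde v_1\|_{L^2}<\delta$ for all large $n$.
Combining this with \thetag{3-13} and \thetag{3-15}, we get
$$
\limsup_{n\to\infty}r_\phi(\mu_n)^{1/2}\le\delta+\Big(1-\frac1{8k^2}\Big)^{1/2}r^{1/2}.
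$$
Since $\delta$ is arbitrary, \thetag{3-3} is proved.

The continuity points of an upper semicontinuous function form a residual set.
By \thetag{3-3}, $r_\phi$ vanishes at each of its continuity points.
As $\Cal D$ is countable, there is a residual set of $\mu\in\Cal W$ for which $\Cal D\subset\Cal H_\mu$, and hence $\Cal H_\mu=L^2(X,\mu)$.
Fix such a $\mu$.
Then $L^2_0(X,\mu)$ is the orthogonal sum of the cyclic spaces of the vectors $\xi^i_1$, and
$$
\langle U_T(g)\xi^i_1,\xi^i_1\rangle=p_i(g^{-1})=\langle\lambda(g)p_i,p_i\rangle.
$$
By \thetag{3-1}, $U_T\cong\rho$.

{\sl Step 6.}
Finally we treat freeness and entropy.
Since $T$ is mixing and $L^2_0(X,\mu)\ne0$, the measure $\mu$ is nonatomic.
Let $X_g$ be the set of fixed points of $T_g$.
If $A_1,\dots,A_m$ partition $X$ into sets of equal measure, then
$$
\mu(X_g)\le\sum_j\mu(T_gA_j\cap A_j)\to1/m\quad\text{as }g\to\infty.
$$
Hence $\mu(X_g)\to0$ as $g\to\infty$.
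The function $g\mapsto\mu(X_g)$ is constant on conjugacy classes.
So if $\mu(X_g)>0$, then $g$ has a finite conjugacy class and therefore an infinite centralizer.
The centralizer preserves $X_g$, and mixing gives $\mu(X_g)=1$.
As $\rho$ is faithful, $g=1$.
Thus $T$ is free.

Suppose that $h(T)>0$.
A free ergodic action of positive entropy has a nontrivial Bernoulli factor, by Sinai's theorem for amenable groups (\cite{OrWe}, see also \cite{Se}).
The Koopman representation of such a factor contains $\lambda^{\oplus\infty}$.
Conversely, $\lambda^{\oplus\infty}$ contains $\rho$ by \thetag{3-1}.
Two representations which contain each other are equivalent, so $\rho\cong\lambda^{\oplus\infty}$.
For every other $\rho$ we conclude that $h(T)=0$.
This applies to $\rho=\lambda$, whose commutant is finite, and Theorem~0.1 follows.

In the remaining case $\rho\cong\lambda^{\oplus\infty}$, take an action $T$ given by Theorem~0.1.
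The diagonal action $T\times T$ is free, mixing of all orders and of entropy $0$.
Its Koopman representation is $\lambda\oplus\lambda\oplus(\lambda\otimes\lambda)\cong\lambda^{\oplus\infty}$.
This completes the proof of Theorem~0.2.

\Refs
\widestnumber\key{MaNa}

\ref\key Ar
\by E. Ar{\i}kan
\paper Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels
\jour IEEE Trans. Inform. Theory \vol 55 \yr 2009 \pages 3051--3073
\endref

\ref\key Bo
\by J. Bourgain
\paper On the spectral type of Ornstein's class one transformations
\jour Israel J. Math. \vol 84 \yr 1993 \pages 53--63
\endref

\ref\key Da1
\by A. I. Danilenko
\paper Mixing actions of $0$-entropy for countable amenable groups
\paperinfo arXiv:1610.07285
\endref

\ref\key Da2
\bysame
\paper A survey on spectral multiplicities of ergodic actions
\jour Ergodic Theory Dynam. Systems \vol 33 \yr 2013 \pages 81--117
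\endref

\ref\key Fo
\by E. Formanek
\paper The type I part of the regular representation
\jour Canad. J. Math. \vol 26 \yr 1974 \pages 1086--1089
\endref

\ref\key Gu
\by M. Guenais
\paper Morse cocycles and simple Lebesgue spectrum
\jour Ergodic Theory Dynam. Systems \vol 19 \yr 1999 \pages 437--446
\endref

\ref\key KaLe
\by A. Kanigowski and M. Lema\'nczyk
\paper Spectral theory of dynamical systems
\paperinfo arXiv:2006.11616
\endref

\ref\key MaNa
\by J. Mathew and M. G. Nadkarni
\paper A measure preserving transformation whose spectrum has Lebesgue component of multiplicity two
\jour Bull. London Math. Soc. \vol 16 \yr 1984 \pages 402--406
\endref

\ref\key Op1
\by OpenAI
\paper A smooth three-torus diffeomorphism with simple Lebesgue spectrum
\paperinfo preprint, github.com/openai/math \yr 2026
\endref

\ref\key Op2
\bysame
\paper Rokhlin's multiple-mixing problem for one transformation
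\paperinfo preprint, github.com/openai/math \yr 2026
\endref

\ref\key OrWe
\by D. S. Ornstein and B. Weiss
\paper Entropy and isomorphism theorems for actions of amenable groups
\jour J. Analyse Math. \vol 48 \yr 1987 \pages 1--141
\endref

\ref\key Po
\by S. Popa
\paper Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I
\jour Invent. Math. \vol 165 \yr 2006 \pages 369--408
\endref

\ref\key Se
\by B. Seward
\paper Positive entropy actions of countable groups factor onto Bernoulli shifts
\jour J. Amer. Math. Soc. \vol 33 \yr 2020 \pages 57--101
\endref

\ref\key Ta
\by K. F. Taylor
\paper The type structure of the regular representation of a locally compact group
\jour Math. Ann. \vol 222 \yr 1976 \pages 211--224
\endref

\ref\key Ti
\by S. V. Tikhonov
\paper Complete metric on mixing actions of general groups
\paperinfo arXiv:1207.5255
\endref

\endRefs

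\enddocument
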